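\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ve}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\lap}{\lessapprox}
\newcommand{\gap}{\gtrapprox}
\newcommand{\hh}{\mathsf{h}}
\newcommand{\mm}{\mathsf{m}}
\DeclareMathOperator{\ex}{ex}
\newcommand{\Step}[2]{\medskip\noindent\textit{Step #1: #2.}}

\begin{document}

\title{A linear bound for point sets avoiding near-integer distances}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
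Let $N_d(X,\delta)$ be the largest size of a subset of a ball of radius $X$ in $\R^d$ whose pairwise distances all differ from every integer by at least $\delta$. Erd\H{o}s and S\'ark\"ozy asked whether $N_d(X,\delta)/X$ tends to infinity for some $d$ and $\delta$. Goenka and Moore proved that $N_d(X,\delta)=O_{d,\delta}(X^{d/2})$, and gave a linear lower bound for $d\ge4$ and small $\delta$.

We answer the question in the negative: $N_d(X,\delta)/X$ converges to a finite limit for all $d$ and $\delta$. In particular, $N_d(X,\delta)=\Theta_{d,\delta}(X)$ for $d\ge4$ and small $\delta$. This follows from a structure theorem: all but $X^{1-c}$ points of such a set lie within distance $X^{1-c}$ of a single line.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\in\mathbb N$ and $\delta\in(0,1/2)$. Call a set in $\R^d$ \emph{avoiding} if the distance between any two of its points differs from every integer by at least $\delta$. Let $N_d(X,\delta)$ be the largest size of an avoiding subset of a closed ball of radius $X$.

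The problem of estimating $N_2(X,\delta)$ goes back to Erd\H{o}s. S\'ark\"ozy~\cite{Sar} constructed planar examples of size $X^{1/2-\ve}$ when $\delta$ is small in terms of $\ve$, and Konyagin~\cite{Kon} proved that $N_2(X,\delta)=O_\delta(X^{1/2})$. For higher dimensions, Erd\H{o}s and S\'ark\"ozy raised the following question (see \cite[Question~1.1]{GM}).

\begin{question}\label{ques}
Are there $d$ and $\delta$ such that $N_d(X,\delta)/X\to\infty$ as $X\to\infty$?
\end{question}

The closest earlier work is that of Goenka and Moore~\cite{GM}. By extending Konyagin's method, they bounded $N_d(X,\delta)$ by a constant times $X^{(d-1)/2}$ for $d\equiv1,2\pmod4$, $X^{d/2}$ for $d\equiv3\pmod4$, and $X^{(d-1)/2}\log X$ for $d\equiv0\pmod4$. For small $\delta$ they also proved $N_3(X,\delta)=\Omega_\delta(X^{1-\ve})$ and $N_4(X,\delta)=\Omega_\delta(X)$. We show that the answer to Question~\ref{ques} is no.

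\begin{theorem}\label{thm:main}
For every $d\in\mathbb N$ and $\delta\in(0,1/2)$, the limit
\[
\gamma_d(\delta)\coloneqq\lim_{X\to\infty}\frac{N_d(X,\delta)}{X}
\]
exists and is finite. In particular, $N_d(X,\delta)=O_{d,\delta}(X)$.
\end{theorem}

By the construction in \cite{GM}, $\gamma_d(\delta)>0$ for $d\ge4$ and small $\delta$. We shall see that it is also positive for every $\delta<1/2$ once $d$ is large. These examples stay close to a line, and we deduce Theorem~\ref{thm:main} from the fact that every large example does so.

\begin{theorem}\label{thm:line}
For every $d$ and $\delta$ there is $c\in(0,1)$ such that the following holds for large $R$. For every avoiding set in $\R^d$ of diameter at most $R$, there is a line that passes within distance $R^{1-c}$ of all but at most $R^{1-c}$ of its points.
\end{theorem}

The main step, Proposition~\ref{prop:key}, says that an avoiding set looks like a line at almost every scale. As in Vinogradov's method, we form sums and differences of the functions $x\mapsto|x-y|$, with $y$ in the set, and regard them as polynomials on a small cluster. They generate an approximate group. At a typical scale this group splits into homogeneous parts about most points of the cluster. Comparing the splittings at two points shows that it is stable under differentiation along their difference. This step is modelled on the product structure and commutator argument of Einsiedler and Katok~\cite{EK}. If the cluster is not line-like, the group contains polynomials of large degree. Repeated differentiation then produces long products, and the sum-product theorem of Bourgain~\cite{Bou}, in the form given by He and de Saxc\'e~\cite{HS}, gives a contradiction.

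Theorems~\ref{thm:main} and~\ref{thm:line} are proved in Section~\ref{sec:upper}. Section~\ref{sec:lower} contains the lower bound for all $\delta$, and Section~\ref{sec:end} some remarks.

\section{Upper bound}\label{sec:upper}

We first deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:line}, and the latter from Proposition~\ref{prop:key}. We then prove three auxiliary lemmas, and finally the proposition.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $Rf(R)$ be the largest size of an avoiding set of diameter at most $R$. If $R^{1-c/2}\le r\le R^{1-c/4}$, a cylinder of length $R$ and radius $R^{1-c}$ can be cut into $(1+O(R^{-c/4}))R/r$ pieces of diameter at most $r$. So Theorem~\ref{thm:line} gives
\[
f(R)\le(1+O(R^{-c/4}))f(r)+R^{-c}.
\]
Fix a large $r_0$. Every sufficiently large $R$ is joined to $r_0$ by a chain of such steps, and the errors along the chain sum to $O(r_0^{-c/4})$. Hence
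\[
\limsup_{R\to\infty}f(R)\le(1+O(r_0^{-c/4}))f(r_0)+O(r_0^{-c/4}),
\]
so $f$ has a finite limit. Finally, $Rf(R)-R^{1-c}\le N_d(X,\delta)\le2Xf(2X)$ when $R/2+R^{1-c}=X$.
\end{proof}

\subsection{Conventions and the main proposition}

We work with sequences of configurations and take limits along a nonprincipal ultrafilter. Points, sets, maps and a parameter $\lambda\to\infty$ depend on a suppressed index. Dimensions, degrees, exponents and implied constants are \emph{fixed}, that is, independent of the index, unless we say otherwise. Put
\[
\ex a\coloneqq\lim\frac{\log a}{\log\lambda}.
\]
Write $a\lap b$ if $\ex(a/b)\le0$, and $a\approx b$ if $a\lap b\lap a$. A quantity $a$ is \emph{small} if $\ex|a|<0$. \emph{Few} means $\lap1$ many, and a subset is \emph{wide} if its relative size is $\approx1$. The ring of real sequences with $|a|\lap1$, modulo the small ones, is a real closed field $\K$.

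We use diagonalisation freely: if any finitely many of countably many inequalities can be satisfied together, then all can. Thus estimates valid for every sequence of points are uniform, and a quantity that is always small is at most $\lambda^{-c}$ for one fixed $c>0$. Likewise, a parameter that may take any fixed value may instead tend slowly to its limit.

Round exponents to a grid whose mesh tends slowly to zero. A \emph{$\rho$-cell} of a finite set $P\subset[0,1)^d$ is a nonempty intersection of $P$ with a dyadic cube of the corresponding side $\approx\lambda^{-\rho}$. We call $P$ \emph{regular} if, for $0\le\rho\le1$, all $\rho$-cells have size $\approx\lambda^{-\beta(\rho)}|P|$. The function $\beta$ is then Lipschitz. Pigeonholing from the finest cells to the coarsest gives a wide regular subset of any $P$. At the same time, we can arrange that countably many bounded exponents attached to the cells depend only on $\rho$. If $P$ is regular, the cells of a wide regular subset are wide in the cells of $P$.

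Let $A^{(\ell)}$ be the $\ell$-fold sumset of $A$. For a symmetric convex set $N$, let $\mathcal N(A,N)$ be the number of translates of $N$ needed to cover $A$, and put $\dim(A/N)\coloneqq\ex\mathcal N(A,N)$. An \emph{approximate group} is a bounded symmetric set $G\ni0$ such that few translates of $G$ cover $G^{(2)}$. In this case $G^{(2)}\cap N$ is an approximate group, few of its translates cover $G^{(\ell)}\cap\lambda^{o(1)}N$, and
\begin{equation}\label{eq:chain}
\dim(G/N')=\dim(G/N)+\dim\big((G^{(2)}\cap N)/N'\big)\qquad\text{for }N'\subset N.
\end{equation}
These are the usual covering arguments; see \cite[Chapter~2]{TV}, which also contains Ruzsa's covering lemma.

Write $e(t)=e^{2\pi it}$. We need four known facts.
\begin{enumerate}
\item[(F1)] (Erd\H{o}s--Tur\'an.) If a random variable $t$ stays at distance at least $\delta$ from $\mathbb Z$, then $|\mathbb E\,e(kt)|=\Omega_\delta(1)$ for some integer $1\le k\le O_\delta(1)$.
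\item[(F2)] (Double large sieve~\cite{BI}.) Let $\xi\ge1$. Let $\sigma,\sigma'$ be independent real random variables of size $\lap1$, which lie in any interval of length $1/\xi$ with probability at most $\alpha,\alpha'$ respectively. Then $|\mathbb E f(\sigma)f'(\sigma')e(\xi\sigma\sigma')|^2\lap\xi\alpha\alpha'$ whenever $|f|,|f'|\le1$.
\item[(F3)] (Weighted Balog--Szemer\'edi--Gowers theorem, after Bourgain and Gamburd; see~\cite{Tao}.) Let $\mu$ be a finitely supported symmetric probability measure on a lattice with $\|\mu*\mu\|_2\gap\|\mu\|_2$. Then there is an approximate group $H$ with $|H|\lap\|\mu\|_2^{-2}$, some translate of which has measure $\gap1$.
\item[(F4)] (\cite[Theorem~2.1]{HS}; \cite{Bou} for $\R$.) For $s>0$ there are $j$ and $\ve>0$ such that the following holds when $|\xi|$ is large. Let $\mu$ be a probability measure on the ball $B(0,|\xi|^\ve)$ of $\R$ or $\mathbb C$. Suppose that for $\varrho\ge1/|\xi|$, the $\varrho$-neighbourhood of each proper real affine subspace has measure at most $|\xi|^\ve\varrho^s$. Then the law of the product of $j$ independent samples of $\mu$ has Fourier transform of modulus at most $|\xi|^{-\ve}$ at $\xi$.
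\end{enumerate}

Let $\lambda^{-\sigma_j(\rho,w)+o(1)}$ be the largest proportion of a $\rho$-cell that lies within $\lambda^{-\rho-w}$ of a $j$-dimensional affine subspace. We include in regularity that $\sigma_j$ does not depend on the cell. It is a Lipschitz function. Put
\[
s_j(\rho)\coloneqq\liminf_{w\to0^+}\sigma_j(\rho,w)/w.
\]

\begin{proposition}\label{prop:key}
If $P$ is regular and $\lambda P$ is avoiding, then $s_1(\rho)=0$ for almost every $\rho\in(0,1)$.
\end{proposition}

\subsection{From local lines to one line}

Assume Proposition~\ref{prop:key}. Since $\beta(\rho+w)-\beta(\rho)\le w+\sigma_1(\rho,w)$, we have $\beta'\le1$ almost everywhere. Also $\beta(1)=\ex|P|$. So if $|P|\gap\lambda$, then $\beta(\rho)=\rho$ throughout, and we call $A=\lambda P$ \emph{full}. Wide regular subsets of full sets are full. A \emph{cell of size $a$} of $A$ is the dilate of a $(1-a)$-cell, and has diameter $\approx\lambda^a$.

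An \emph{$(a,w)$-segment} with unit direction $v$ is a set of at least $\lambda^{0.9w}$ points lying at distance $\lap\lambda^{a-w}$ from points $x_0+\lambda^a\sigma v$, where the numbers $\sigma$ are $\lambda^{-w}$-separated and $|\sigma|\lap1$. Put
\[
\Gamma(x,v;y,v')\coloneqq\langle(x-y)\wedge v,(x-y)\wedge v'\rangle=|x-y|^2\langle v,v'\rangle-\langle v,x-y\rangle\langle v',x-y\rangle.
\]

\begin{lemma}\label{lem:seg}
Let $a,b\ge2w>0$ and $r=a+b-w/2$. Suppose an avoiding set contains an $(a,w)$-segment with direction $v$ at distance $\lap\lambda^a$ from $x$, and a $(b,w)$-segment with direction $v'$ at distance $\lap\lambda^b$ from $y$. If $|x-y|\lap\lambda^r$, then $\lambda^{-2r}\Gamma(x,v;y,v')$ is small.
\end{lemma}

\begin{proof}
We may assume $|x-y|\approx\lambda^r$. By Taylor's theorem, the distance between the points with parameters $\sigma,\sigma'$ is $f(\sigma)+f'(\sigma')-\xi\sigma\sigma'$ up to an error $\lap\lambda^{-w/2}$. Here $f,f'$ are some functions and $\xi=\lambda^{a+b}\Gamma/|x-y|^3$, so that $|\xi|\approx\lambda^{w/2-2r}|\Gamma|$. If $|\xi|\ge1$, then (F1) and (F2) give $1\lap|\xi|(\lambda^{0.1w}/|\xi|)^2$. Hence $|\xi|\lap\lambda^{0.2w}$.
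\end{proof}

Let $v\colon A\to S^{d-1}$. Say that $A$ is \emph{flat at $r$ along $v$} if, for some $c>0$, each cell of size $r$ lies within $\lambda^{r-c}$ of a line whose direction is within $\lambda^{-c}$ of $\pm v(x)$ for all $x$ in the cell. If $A$ is full, it is then uniformly flat on an interval with right endpoint $r$. For $a$ in this interval and all sufficiently small $w$, its cells of size $a$ contain $(a,w)$-segments with these directions.

\begin{lemma}\label{lem:add}
Let $A$ be full, $a,b\ge2w>0$ and $r=a+b-w/2\le1$. Suppose that for every $x\in A$, the cells of sizes $a$ and $b$ at $x$ contain an $(a,w)$-segment and a $(b,w)$-segment respectively, with directions $\pm v(x)$ up to a small error. Then a wide subset of $A$ is flat at $r$ along $v$.
\end{lemma}

\begin{proof}
Take a cell of size $r$ and a point $x_0$ in it. Let $Z\subset\K^{2d}$ be the Zariski closure of the reductions of the pairs $(\lambda^{-r}(x-x_0),v(x))$, with $x$ in the cell. By Lemma~\ref{lem:seg}, $\Gamma$ vanishes on $Z\times Z$. We claim that there are finitely many points and lines such that, for each $(x,v)\in Z$, either $x$ is one of the points or $x+\K v$ is one of the lines.

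By Tarski's principle it suffices to prove this for real algebraic sets. These are finite unions of pieces analytically diffeomorphic to open cubes~\cite{BCR}. Consider an analytic arc $(x(t),v(t))$ in $Z$ with $x$ nonconstant, parametrised locally by the arc length of $x$. Evaluating $\Gamma$ at the times $t$ and $t+\ve$ gives $\ve^2|\dot x\wedge v|^2+O(\ve^3)$, so $v=\pm\dot x$. The expansion is then $-\ve^4|\dot v|^2/4+O(\ve^5)$, so $v$ is constant. Thus any two elements $(x,v),(y,v')$ of one piece with $x\ne y$ have $v$ and $v'$ parallel to $x-y$. This proves the claim.

By diagonalisation, the claim holds for the actual points with error $\lambda^{-c}$, where $c$ and the number of points and lines do not depend on the cell. Since $A$ is full, the neighbourhoods of the exceptional points contain a small proportion of the cell. Keep the points belonging to the most popular line in each cell.
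\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:line}]
We first show that, for finitely many prescribed $r\in[1/2,1]$, a full set has a wide subset that is flat at all of them along one field $v$. We pass to wide regular subsets finitely many times.

By Proposition~\ref{prop:key} there are arbitrarily small $a$, and $w\le a/2$, with $\sigma_1(1-a,w)\le w/20$. Every cell of size $a$ then contains an $(a,w)$-segment. Lemma~\ref{lem:add} with $b=a$ gives uniform flatness on an open interval $I\subset(0,1/4)$, along some $v_1$. In the same way we get uniform flatness, along some $v$, on an open interval containing a number $0<t<|I|$. Repeated use of Lemma~\ref{lem:add} gives flatness along $v$ at all multiples of $t$ in $(0,1]$. One multiple lies in $I$, so $v_1=\pm v$ up to a small error. Every $r\in[1/2,1]$ lies in $jt+I$ for some $j\ge1$, and Lemma~\ref{lem:add} gives flatness at $r$.

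Now suppose the theorem is false. Then there is an avoiding set in $[0,\lambda)^d$ such that, for every line, $\gap\lambda$ of its points are at distance $\gap\lambda$ from that line. Take a full subset $A_1$ that is flat at $1/2$ and at $1$ along $v_1$, and let $L_1$ be its line. Among the points at distance $\gap\lambda$ from $L_1$, take a full subset $A_2$ that is flat at $b$ and at $1$ along $v_2$, with line $L_2$. Here $b>1/2$ is so close to $1/2$ that $A_1$ is uniformly flat around $1-b$.

Apply Lemma~\ref{lem:seg} with $a=1-b+w/2$ and $w$ sufficiently small. After rescaling by $\lambda^{-1}$, each $A_i$ reduces to infinitely many points of $L_i$. So $\Gamma$, evaluated with the directions $v,v'$ of the two lines, vanishes identically on $L_1\times L_2$ over $\K$. Write $x-y=z+\sigma v-\sigma'v'$. The coefficient of $\sigma\sigma'$ in $\Gamma$ is $|v\wedge v'|^2$, so $v'=\pm v$, and then $\Gamma=\pm|z\wedge v|^2$. Hence $L_1=L_2$ over $\K$, contrary to the choice of $A_2$.
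\end{proof}

\subsection{Three auxiliary lemmas}

The first lemma is a variant of Lyapunov's regularity criterion for triangular systems. Let $\|\cdot\|_\tau$, for $\tau\ge0$, be a monotone family of seminorms. Call finitely many vectors $e_i$ \emph{straight with rates $b_i$} if, uniformly in the coefficients,
\[
\ex\Big\|\sum_i\alpha_ie_i\Big\|_\tau=\max_i(\ex|\alpha_i|+b_i\tau)+o(\tau).
\]
Here $o(\tau)$ refers to $\tau\to0$, and the error vanishes at $\tau=0$.

\begin{lemma}\label{lem:straight}
Let $e_1,\dots,e_n$ be straight, with span $V$. Suppose that the $\|\cdot\|_\tau$-distance from $f$ to $V$ has exponent $b\tau+o(\tau)$. Then some $e\in f+V$ extends them to a straight family, with rate $b$. The error terms depend only on the rates and the given error terms.
\end{lemma}

\begin{proof}
Let $f_\tau=f+\sum_ig_i(\tau)e_i$ attain the distance. Measuring $f_\tau-f_{\tau'}$ in the smaller of the two seminorms gives, for $\tau'\le\tau$,
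\[
\ex|g_i(\tau)-g_i(\tau')|\le(b-b_i)\tau+O(\tau-\tau')+o(\tau).
\]
By subdividing $[\tau',\tau]$, we may replace the right side by $\sup_{\tau'\le t\le\tau}((b-b_i)t+o(t))$. Put $g_i=g_i(0)$ if $b_i\le b$. Otherwise put $g_i=g_i(\tau_0)$, for a sufficiently small fixed $\tau_0$. In both cases $\ex|g_i-g_i(\tau)|\le(b-b_i)\tau+o(\tau)$. So $e=f+\sum_ig_ie_i$ satisfies $\ex\|e\|_\tau\le b\tau+o(\tau)$, and straightness follows from the triangle inequality.
\end{proof}

The second lemma gives the splitting. Let $\Lambda\subset\R^D$ be an approximate group of diameter $\lambda^{O(1)}$. For $a\in\R^D$ put
\[
M(a)\coloneqq\prod_k[-\lambda^{a_k},\lambda^{a_k}],\qquad\hh(a)\coloneqq\dim(\Lambda/M(a)),\qquad\Lambda(a)\coloneqq\Lambda^{(2)}\cap M(a).
\]
The function $\hh$ is Lipschitz and nonincreasing in each coordinate.

\begin{lemma}\label{lem:split}
Let $\chi,b\in\R^D$ with all $b_k>0$, let $\gamma\in\R$, and put $S=\{k:\chi_k/b_k\le\gamma\}$. For $w>0$ there is a function $\Delta\ge0$, determined by $\hh$, such that the projection of $\Lambda(a)$ to $\R^S$ is covered by $\lap\lambda^{\Delta(a)}$ translates of $\Lambda(a)+M(a-wb)$, and
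\[
\int_0^T\!\int_{T'}^{2T'}\Delta(\tau\chi+tb)\,dt\,d\tau=O(w^2T)\qquad\text{for }w\le T'\le T.
\]
The implied constant depends only on $\chi$, $b$ and $\gamma$.
\end{lemma}

\begin{proof}
Write $b=b'+b''$, with $b'$ supported on $S$ and $b''$ on its complement. Put
\[
f_1(a)=\hh(a-wb')-\hh(a),\quad f_2(a)=\hh(a-wb'')-\hh(a),\quad\mm(a)=\hh(a-wb)-\hh(a).
\]
By \eqref{eq:chain}, these are the dimensions modulo $M(a-wb)$ of the two projections of $\Lambda(a)$ and of $\Lambda(a)$ itself. So $f_1$ is nondecreasing in the coordinates outside $S$, and $f_2$ in those in $S$. Ruzsa's lemma gives the covering statement with
\[
\Delta(a)=f_1(a)+f_2(a)-\mm(a)=f_1(a)-f_1(a-wb'').
\]

Let $\Psi(a)=\int_{T'}^{2T'}f_1(a+tb)\,dt$. Moving $a$ by $O(w)$ along $b$ changes $\Psi$ by $O(w^2)$. Decreasing coordinates outside $S$ does not increase $\Psi$. Increasing coordinates in $S$ by $O(w)$ increases $\Psi$ by at most $O(w^2)$. Indeed, $f_1(a)=\mm(a)-f_2(a-wb')$, and the integral of $\mm$ telescopes to an $O(w)$-Lipschitz function of $a$.

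Choose $C$ with $C(\chi_k-\gamma b_k)\ge b_k$ for all $k\notin S$. The three observations give
\[
\Psi(a-Cw\chi)\le\Psi(a-wb'')+O(w^2).
\]
So the inner integral in the lemma is at most $\Psi(\tau\chi)-\Psi((\tau-Cw)\chi)+O(w^2)$. Its integral in $\tau$ telescopes, and $\Psi=O(wT)$.
\end{proof}

The third lemma is a sum-product statement. Let $\mathcal H\subset[-1,1]^n$ contain the standard basis, and let $\varsigma\colon\R^n\to\R^m$ be linear with norm $\lap1$. Suppose that, for some $s>0$, the set $\varsigma(\mathcal H)$ carries a probability measure such that
\begin{equation}\label{eq:frost}
\text{the $\lambda^{-c}$-neighbourhood of any affine hyperplane has measure $\lap\lambda^{-sc}$, for all $c>0$.}
\end{equation}
In particular $\varsigma$ has a right inverse of norm $\lap1$. In the tensor algebra of $\R^n$, a \emph{word} is a product of basis vectors. Let $\mathcal W_j$ consist of $0$ and the products $\pm h_1\cdots h_j$ with $h_i\in\mathcal H$. Let $\mathcal J$ be the kernel of the homomorphism onto the symmetric algebra of $\R^m$ induced by $\varsigma$.

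\begin{lemma}\label{lem:sp}
Let $K,r$ be fixed and let $k\to\infty$. Let $\Theta\colon(\R^n)^{\otimes k}\to\R^K$ be a linear map that vanishes on the degree $k$ part of $\mathcal J^r$, and whose largest value on a word has norm $\approx1$. Then for each $\ve>0$ there is a fixed $\ell$ such that, for all sufficiently small $c>0$, the set $\Theta(\mathcal W_k^{(\ell)})$ contains $\gap\lambda^{(1-\ve)c}$ points that are $\lambda^{-c}$-separated and lie at distance $\lap\lambda^{-c}$ from a line.
\end{lemma}

\begin{proof}
Let $\mathcal T$ be the tensor algebra of $\K^n$. Call $g\in\mathcal T_j$ \emph{null} if $\Theta(\omega g)$ is small for all words $\omega$ of length $k-j$. The null elements span a left ideal $I$. It contains $\mathcal J^r$, and it contains no $\mathcal T_j$. Let $\mathcal C\subset\mathcal J$ be the commutator ideal, and take the largest $i\ge0$ with $\mathcal C^i\not\subset I$. Choose a homogeneous $g_0\in\mathcal C^i\setminus I$ with integer coefficients, and replace $\Theta$ by $\Theta(\,\cdot\,g_0)$. Now $\mathcal C\subset I$, so $\mathcal A=\mathcal T/I$ is a commutative graded algebra of Krull dimension $d'\ge1$.

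Let $\mathcal R_j\subset\mathcal T_j$ be the additive group generated by the reduction of $\mathcal W_j$. Choose a system of parameters $z_1,\dots,z_{d'}\in\mathbb Z^n\subset\mathcal R_1$ for $\mathcal A$. For large $j$, the degree $j$ part of $\mathcal A/(z_2,\dots,z_{d'})$ is identified with the finite-dimensional algebra
\[
\mathcal B_0=\mathcal A/(z_1-1,z_2,\dots,z_{d'}).
\]
The images of the groups $\mathcal R_j$ in $\mathcal B_0$ increase with $j$. We claim that in every quotient $\mathcal B$ of $\mathcal B_0$, the image of $\mathcal R_j$ is \emph{open} for large $j$, meaning that it contains a neighbourhood of $0$. Lift the quotient map to a real matrix. By diagonalisation, openness means that for some $\ell$ and $c>0$, the image of $\mathcal W_j^{(\ell)}$ is $\lambda^{-c}$-dense in a ball about $0$ of radius $\approx1$.

For openness it suffices to find a probability measure $\nu$ on such an image with $|\widehat\nu(\xi)|\lap|\xi|^{-c}$ for $1\le|\xi|\le\lambda^c$, for some $c>0$. Indeed, take a high convolution power of $\nu*\check\nu$, where $\check\nu$ is the reflection of $\nu$, and smooth it with a positive definite bump at scale $\lambda^{-c/2}$. The result is $\gap1$ at the origin and has gradient $\lap1$.

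We prove the claim by induction on $\dim\mathcal B$. If $\mathcal B$ is a field, it is $\K$ or $\K(\sqrt{-1})$. The map $\K^n\to\mathcal B$ is then onto, and it factors through $\varsigma$ because $\mathcal J^r\subset I$. So \eqref{eq:frost} and (F4) supply $\nu$.

Otherwise let $\mathfrak a$ be a minimal nonzero ideal. We show that the image of some $\mathcal R_j$ contains a neighbourhood of $0$ in a nonzero ideal. If it contains a nonzero $f\in\mathfrak a$, this follows by induction, as $\mathfrak a=f\mathcal B$ is isomorphic to a proper quotient of $\mathcal B$. Suppose that this happens for no $j$. By induction, for large $j$ the image contains the graph of a function $f$ from a ball in $\mathcal B/\mathfrak a$ to $\mathfrak a$. In real terms,
\[
|f|\lap1\qquad\text{and}\qquad|f(x+y)-f(x)-f(y)|\le\lambda^{-c}.
\]
We argue as in Hyers's stability theorem~\cite{Hye}. For $N=\lceil\lambda^{c/2}\rceil$ and integers $|i|\le N$, we have $f(ix/N)=(i/N)f(x)+O(\lambda^{-c/2})$. In particular $f$ is small on the ball shrunk by the factor $N$, and it follows that $f$ is linear up to a small error. So the image contains a neighbourhood of $0$ in a nonzero subspace. Multiplying by words and adding, we may replace this subspace by the ideal it generates.

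Apply the induction hypothesis modulo the ideal just found. It follows that, for suitable $j,\ell,c$, the $\lambda^{-c}$-neighbourhood of the image of $\mathcal W_j^{(\ell)}$ has volume $\gap1$. For a functional $\xi$ on $\mathcal B$, the bilinear form $\xi(xy)$ has norm $\gap|\xi|$. By Plancherel's theorem, the product of two independent uniform points of this neighbourhood has Fourier transform $\lap|\xi|^{-1/2}$. This supplies $\nu$ in degree $2j$ and proves the claim.

Filter $\mathcal A_j$ by the powers of the ideal $(z_2,\dots,z_{d'})$. By the claim, $\mathcal R_j$ induces an open subgroup of each successive quotient, except for the last $O(1)$. These have total dimension $O(j^{d'-2})$, whereas $\dim\mathcal A_j=\Omega(j^{d'-1})$. So for suitable $j,\ell$ and all sufficiently small $c$, the image of $\mathcal W_j^{(\ell)}$ in $\mathcal A_j$ contains $\gap\lambda^{(1-\ve/K)c\dim\mathcal A_j}$ points that are $\lambda^{-c}$-separated.

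By the definition of $I$, finitely many maps $\Theta(\omega_i\,\cdot\,)\colon\mathcal A_j\to\K^K$ are jointly injective. Select coordinates on $\mathcal A_j$ greedily from their components, taking $n_i\le K$ from the $i$th map. By pigeonhole, for some $i$ with $n_i\ge1$ we can fix the earlier coordinates to within $\lambda^{-c}$ and retain $\gap\lambda^{(1-\ve/K)cn_i}$ separated values of these $n_i$ coordinates. Fixing all but one of them as well leaves $\gap\lambda^{(1-\ve)c}$ values. Their images under $\Theta(\omega_i\,\cdot\,)$ are the required points.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:key}}

Suppose that $s_1>0$ on a set of positive measure. Steps 1--4 put the set into a normal form. Step 5 constructs an approximate group of functions, Step 6 finds operators that preserve it, and Step 7 contradicts Lemma~\ref{lem:sp}.

\Step{1}{reduction to a subspace}
Let $m$ be the largest integer such that $s_{m-1}>0$ on a set of positive measure. Then $2\le m\le d$, and $s_m=0$ almost everywhere. Choose $s,w_0>0$ such that the set of $\rho$ with $\sigma_{m-1}(\rho,w)\ge2sw$ for all $w\le w_0$ has positive measure. Take a density point $\rho_1<1$ of this set with $s_m(\rho_1)=0$, and a sufficiently small $w_1<(1-\rho_1)/3$ with $\sigma_m(\rho_1,w_1)\le sw_1/10$.

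Replace $P$ by a wide regular subset of the corresponding slab in one $\rho_1$-cell. A $\rho$-cell thereby shrinks by a factor $\approx\lambda^{f(\rho)}$, where $f\ge0$ is nonincreasing and $f(\rho_1)\le sw_1/10$. Counting subcells shows that $\sigma_{m-1}(\rho,w)$ decreases by at most $f(\rho)-f(\rho+w)$. Moreover $|f'|<s$ on at least nine tenths of $[\rho_1,\rho_1+w_1]$.

We therefore obtain $\ve_0>0$, an exponent $\rho_*$ and a set $E_0\subset(\rho_1,\rho_*-\ve_0)$ of positive measure with the following properties, in suitable Euclidean coordinates. The set $P$ lies within $\lambda^{-\rho_*-\ve_0}$ of $\R^m\subset\R^d$, and $1-2\rho_*+\rho_1\ge\ve_0$. For $\rho\in E_0\cup\{\rho_*\}$ and $w\le\ve_0$,
\begin{equation}\label{eq:nc}
\text{a proportion $\lap\lambda^{-sw}$ of any $\rho$-cell projects within $\lambda^{-\rho-w}$ of any hyperplane of $\R^m$.}
\end{equation}

Represent each $\rho_*$-cell by the projection $u\in\R^m$ of one of its points. These labelled points form a set $U$, which inherits the cells of $P$. We shall pass to wide regular subsets of $U$, and this preserves \eqref{eq:nc}. For a function $f$ on a cell $Q$ of $U$, write $\|f\|_Q=\max_Q|f|$.

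Let $E\subset E_0$ be a closed set of positive measure whose points are limits of $E_0$ from the right. If $\rho\in E$, $Q$ is a $\rho$-cell and $x\in Q$, then every polynomial $q=\sum_\alpha q_\alpha(u-x)^\alpha$ of fixed degree satisfies
\begin{equation}\label{eq:poly}
\|q\|_Q\approx\max_\alpha|q_\alpha|\lambda^{-\rho|\alpha|}.
\end{equation}
To see this, rescale $Q$ to unit size, and suppose that $q$ has coefficient norm $1$ but is small on $Q$. Then some derivative of $q$, possibly $q$ itself, is small on $Q$ and has gradient $\approx1$ at a point of $Q$. For all sufficiently small $\tau$, the subcell of relative size $\lambda^{-\tau}$ at that point is at distance $\lap\lambda^{-2\tau}$ from a hyperplane. This contradicts \eqref{eq:nc} when $\rho+\tau\in E_0$.

\Step{2}{an approximate group in each $\rho_*$-cell}
For $x$ in the cell represented by $u$, let $\mathbf j(x)\in\R^K$ list the monomials of degrees $1,\dots,\lceil2/\ve_0\rceil$ in $\lambda^{\rho_*}(x-u)$, rounded to $\lambda^{-2}\mathbb Z$. Let $\varpi\colon\R^K\to\R^m$ select the linear coordinates along $\R^m$. Choose a symmetric box $N_*$ such that $N_*/2$ contains $B(0,\lambda^{-2})$ and all differences of these vectors. Its sides can be taken $\lap1$, and $\lap\lambda^{-\ve_0}$ in the remaining linear coordinates.

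If $|u-v|\gap\lambda^{\ve_0-\rho_*}$, Taylor's theorem gives a bilinear form $B_{uv}$ of norm $\lap\lambda$, analytic in $u$, such that for $x,y$ in the two cells
\[
\lambda|x-y|=B_{uv}(\mathbf j(x),\mathbf j(y))+f(x)+f'(y)+\text{(small)}
\]
for some functions $f,f'$. Given a fixed number of such points $v_1,\dots,v_p$, put
\[
B_u(F,\mathbf F)=\sum_{l=1}^pB_{uv_l}(F,F_l),\qquad\square(\mu,\nu)=\mathbb E\,e\big(B_u(F-F',\mathbf F-\mathbf F')\big).
\]
Here $\mathbf F=(F_1,\dots,F_p)$, and $F,F'\sim\mu$ and $\mathbf F,\mathbf F'\sim\nu$ are independent.

\begin{lemma}\label{lem:group}
After passing to a wide subset of $U$, there are approximate groups $G_u$ with $B(0,\lambda^{-2})\subset G_u\subset N_*$ and the following properties.
\begin{enumerate}
\item[(i)] For unit $\xi\in\R^m$ and $w\le\ve_0$, the set $\langle\xi,\varpi G_u\rangle$ contains $\gap\lambda^{sw}$ points that are $\lambda^{-w}$-separated.
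\item[(ii)] For all $u,v_1,\dots,v_p$ as above, and all probability measures $\mu$ on $G_u^{(2)}$ and $\nu$ on $\prod_lG_{v_l}^{(2)}$, we have $\square(\mu,\nu)\gap1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mu_u$ be the law of $\mathbf j(x)$ for a uniform point $x$ of the cell. We may assume that, for each fixed $\ell$, the number $\alpha_\ell=\ex\|\mu_u^{*\ell}\|_2^{-2}$ is independent of $u$. These numbers increase to a finite limit $\alpha$. Apply (F3) to $(\mu_u*\check\mu_u)^{*\ell}$, with $\ell\to\infty$ slowly. We get an approximate group $H$ with $|H|\lap\lambda^\alpha$, a translate of which has $\mu_u$-measure $\gap1$. Let $\mu_u'$ be $\mu_u$ conditioned on this translate. It is supported on a translate of $H_u=H^{(2)}\cap(N_*/2)$. Put $G_u=H_u+B(0,\lambda^{-2})$. Then (i) follows from \eqref{eq:nc} at $\rho_*$.

For (ii), apply (F1) to the distances from each point underlying $\mu'_u$ to the points underlying each $\mu'_{v_l}$, and take the most popular tuple of frequencies $(k_l)$. Let $\nu_0$ be the product of the dilates of the $\mu_{v_l}'$ by the $k_l$. Two applications of Cauchy--Schwarz give $\square(\mu_u',\nu_0)=\Omega(1)$. By Jensen's inequality,
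\[
\square\big((\mu_u')^{*\ell},\nu_0^{*\ell}\big)\ge\square(\mu_u',\nu_0)^{\ell^2}.
\]
Let $\ell\to\infty$ slowly, and call these convolution powers $\mu_1$ and $\nu_1$. Then $\square(\mu_1,\nu_1)\gap1$. Also $\mu_1$ is supported on few translates of $H_u$, and $\|\mu_1\|_2^2\lap1/|H_u|$. The same holds for $\nu_1$ and $\prod_lH_{v_l}$.

We have $\square(\mu,\nu_1)=\int\varphi\,d(\mu*\check\mu)$ for a function $0\le\varphi\le1$. The symmetric formula shows that $\square$ does not increase when $\mu$ is convolved with a probability measure. Let $S$ be the support of $\mu_1*\check\mu_1$. By Cauchy--Schwarz, $\sum_S\varphi\gap|H_u|$. Let $\mu$ be supported on $H_u^{(2)}$, and let $\mu_2$ be its convolution with the uniform measure on $S+H_u^{(5)}$, a set of size $\lap|H_u|$. Then $\mu_2*\check\mu_2\gap1/|H_u|$ on $S$, so
\[
\square(\mu,\nu_1)\ge\square(\mu_2,\nu_1)\gap1.
\]
The same argument replaces $\nu_1$ by $\nu$. The balls of radius $\lambda^{-2}$ change the phases by a small amount.
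\end{proof}

\Step{3}{coordinates on these groups}

\begin{lemma}\label{lem:fibre}
After passing to a wide subset of $U$, there are fixed $\kappa>0$ and $b_1,\dots,b_K\ge1$, and bases $e_1(u),\dots,e_K(u)$ of $\R^K$, such that the boxes
\[
N_u(t)=\Big\{\sum_i\alpha_ie_i(u):|\alpha_i|\le\lambda^{-b_it}\Big\}
\]
have the following properties.
\begin{enumerate}
\item[(i)] $N_u(0)\subset\lambda^{o(1)}N_*$, and $\varpi N_u(0)$ contains a ball about $0$ of radius $\gap\lambda^{-\ve_0/4}$.
\item[(ii)] If a linear functional has maximum $\gap\lambda^a$ on $N_u(t)$, then its values on $G_u^{(2)}\cap N_u(t)$ include a $1$-separated set of size $\gap\lambda^{\kappa a-o(t)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $0<\kappa<\min(1/2,s\ve_0/(28K))$. We define symmetric convex bodies $N_t$ for $t\in[0,\kappa]$, on a grid whose mesh $\zeta$ tends slowly to zero. Choose $N_t$ to minimise $\mathcal N(G_u,N)\operatorname{vol}(N)^\kappa$, within a factor $2$, among $N\subset\lambda^{-\zeta}N_{t-\zeta}$. For $t=0$, minimise among $N\subset N_*$.

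The minimum is $\lap\lambda^{Kt}$. Since $\mathcal N(G_u,N)\gap\lambda^{-2K}/\operatorname{vol}(N)$, we get $\operatorname{vol}(N_t)\gap\lambda^{-6K}$, and then $\mathcal N(G_u,N_t)\lap\lambda^{7K\kappa}$. By Lemma~\ref{lem:group}(i), $\varpi N_t$ has width $\gap\lambda^{-\ve_0/4}$ in every direction. If a functional $\xi$ has maximum $\gap\lambda^a$ on $N_t$, compare $N_t$ with $N_t\cap\{|\xi|\le1\}$. Minimality and \eqref{eq:chain} show that $\xi$ takes $\gap\lambda^{\kappa a}$ separated values on $G_u^{(2)}\cap N_t$.

In the norm with unit ball $N_t$, let $d_i(t)$ be the exponent of the distance from the $i$th standard basis vector to the span of the earlier ones. It is bounded, $d_i(t)-t$ is nondecreasing, and we may assume that it is independent of $u$. Take a point $t_0$ at which all $d_i$ are differentiable, and put $b_i=d_i'(t_0)$. After normalising the basis vectors, Lemma~\ref{lem:straight} gives a basis for which $N_u(t)$ and $N_{t_0+t}$ agree up to dilation by $\lambda^{o(t)+o(1)}$.
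\end{proof}

\Step{4}{coordinates on $U$}
The entries of the vectors $e_i(u)$ are arbitrary functions on $U$ of size $\lap1$. We next choose good generators for the module that they span over the polynomials in $u$.

\begin{lemma}\label{lem:module}
After passing to a wide subset of a cell of $U$, and to a closed subset of $E$ of positive measure, there are functions $f_1,\dots,f_r$ on $U$ with the following properties. Every entry of every $e_i(u)$ is within $\lambda^{-3}$ of an element of $\mathcal M=\bigoplus_j\R[u]f_j$ of bounded degree. For $\rho\in E$ and each $\rho$-cell $Q$ there are elements
\[
y_j^Q=\lambda^{c_j(\rho)}\Big(f_j+\sum_{i<j}q^Q_{ij}f_i\Big)
\]
of bounded degree such that, for polynomials $q_j$ of any fixed degree,
\begin{equation}\label{eq:tight}
\Big\|\sum_jq_jy_j^Q\Big\|_Q\approx\max_j\|q_j\|_Q.
\end{equation}
The functions $c_j$ are nondecreasing, Lipschitz on $E$, and differentiable at each point of $E$.
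\end{lemma}

\begin{proof}
We first regularise $U$ so that all the distance exponents that can occur below, truncated at $4$, depend only on $\rho$. We then treat the entries in turn. Suppose that $f_1,\dots,f_{j-1}$ have been kept, and let $f$ be the next entry. For a large fixed $n$, let $\lambda^{-c(\rho)+o(1)}$ be the distance on a $\rho$-cell from $f$ to the combinations of $f_1,\dots,f_{j-1}$ with coefficients of degree at most $n$.

Let $\rho'$ divide $E$ into halves of equal measure. If $c(\rho')>3$, restrict to one $\rho'$-cell and to the upper half of $E$, and discard $f$. Otherwise put $f_j=f$ and $c_j=c$, and let $y_j^Q$ be the normalised error of the best approximation. Restrict to a closed subset of the lower half, of positive measure, on which $c$ is Lipschitz and $c'\le12/|E|$. This bound does not depend on $n$.

Suppose \eqref{eq:tight} fails, so that $\sum_{i\le j}q_iy_i^Q$ is small on $Q$ while $\max_i\|q_i\|_Q=1$. By induction, $|q_j|\approx1$ at some point of $Q$. On the $(\rho+\tau)$-cell at that point, \eqref{eq:poly} shows that $q_i/q_j$ differs by $\lap\lambda^{-N\tau}$ from its Taylor polynomial of degree $N-1$. With $N=n-O(1)$, this gives $c(\rho+\tau)\ge c(\rho)+N\tau$ for all sufficiently small $\tau$. For large $n$ this contradicts the bound on $c'$.
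\end{proof}

Let $Q'\subset Q$ be cells at scales $\rho'>\rho$ in $E$. The triangular polynomial matrix expressing the $y_j^Q$ through the $y_j^{Q'}$ has bounded degree. Its entries are $\lap1$ on $Q'$, by \eqref{eq:tight}, and its diagonal entries are $\lambda^{c_j(\rho)-c_j(\rho')}$. So it and its inverse have entries $\lap\lambda^{O(\rho'-\rho)}$ on $Q$. Consequently, for nested cells in either order,
\begin{equation}\label{eq:compare}
\ex\Big\|\sum_jq_jy_j^Q\Big\|_{Q'}=\ex\max_j\|q_j\|_{Q'}+O(|\rho-\rho'|).
\end{equation}
The implied constant does not depend on the degrees of the $q_j$.

\Step{5}{a large group of functions}
Let $\rho_0$ be a density point of $E$. Take a sufficiently small fixed $\eta>0$ with $\rho_0+\eta\in E$, and put $p=\lfloor\ve_0/(4m\eta)\rfloor$. Implied constants in this step are independent of $\eta$. Choose $u_0\in U$, and write $\bar u=\lambda^{\rho_0}u$.

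Let $\Phi$ be the span of the functions $\partial_1^j|y|$ on $\R^m$, for $1\le j\le mp$. Since $m\ge2$, their gradients are nonzero and homogeneous of distinct degrees, and hence linearly independent. We choose unit vectors $\varphi_l\in\Phi$ and points $v_l$ in the $\rho_0$-cell of $u_0$, for $l=1,\dots,p$, such that
\begin{equation}\label{eq:tri}
|\bar u_0-\bar v_l|\approx1,\qquad|\nabla\varphi_l(\bar u_0-\bar v_l)|\approx1,\qquad\nabla\varphi_l(\bar u_0-\bar v_{l'})=0\quad\text{for }l'<l.
\end{equation}
The last requirement imposes fewer than $mp$ linear conditions on $\varphi_l$. The point $v_l$ is then given by \eqref{eq:poly}, applied to the polynomial vector $|y|^{2mp+1}\nabla\varphi_l(y)$, which vanishes at $0$.

For $\mathbf F\in(\R^K)^p$, define an $\R^K$-valued function on the $(\rho_0+\eta/4)$-cell of $u_0$ by
\[
\psi_{\mathbf F}(u)=\big(B_u(e_i(u),\mathbf F)\big)_{i\le K}.
\]
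Let $\Lambda$ and $W$ be the images of $\prod_lG_{v_l}$ and $N_*^p$ under $\mathbf F\mapsto\psi_{\mathbf F}$. By Taylor's theorem, on a $(\rho_0+a)$-cell this map agrees on $N_*^p$, up to $\lambda^{-1}$, with a linear map into the elements of $\mathcal M^K$ of degree $O(1/a)$. Errors of this size affect nothing below, so we identify the two maps.

For a $\rho$-cell $Q$, put $M_Q=\{\psi:\|\psi_i\|_Q\le1\text{ for all }i\}$, and
\[
h(\rho)=\dim(\Lambda/M_Q),\qquad g(\rho)=\dim(W/M_Q).
\]
Choose a wide regular subset $U'$ of the $(\rho_0+\eta)$-cell of $u_0$ such that these numbers depend only on $\rho$ for the cells $Q$ of $U$ that meet $U'$. Both functions are nonincreasing, and $g\le Kp$. They are Lipschitz on $E$ by \eqref{eq:compare} and \eqref{eq:poly}. By \eqref{eq:chain}, $h$ decreases by no more than $g$ does on any interval.

We claim that
\begin{equation}\label{eq:lower}
h(\rho_0+\eta)\ge ps\ve_0/3.
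\end{equation}
On $N_*\times N_*$, the form $-\lambda^{-1+2\rho_*-\rho_0}B_{uv_l}$ equals the Hessian of $|y|$ at $\bar u-\bar v_l$, composed with $\varpi$, up to an error $\lap\lambda^{-\ve_0}$. Suppose that $\mathbf F\in2N_*^p$ and that $|\psi_{\mathbf F}|\lap1$ on the $(\rho_0+\eta)$-cell of $u_0$. By Lemma~\ref{lem:fibre}(i), on that cell
\[
\Big|\sum_l\big\langle(\nabla\partial_1|y|)(\bar u-\bar v_l),\varpi F_l\big\rangle\Big|\lap\lambda^{-3\ve_0/4}.
\]
Apply \eqref{eq:poly} to a Taylor polynomial of this sum. As $mp\eta\le\ve_0/4$, every unit $\varphi\in\Phi$ satisfies
\[
\Big|\sum_l\big\langle\nabla\varphi(\bar u_0-\bar v_l),\varpi F_l\big\rangle\Big|\lap\lambda^{-\ve_0/2}.
\]
By Lemma~\ref{lem:group}(i), $G_{v_l}$ has a subset $S_l$ of size $\gap\lambda^{s\ve_0/3}$ on which the values $\langle\nabla\varphi_l(\bar u_0-\bar v_l),\varpi F\rangle$ are $\lambda^{-\ve_0/3}$-separated. Take two distinct elements of $\prod_lS_l$, and let $l$ be the last index at which they differ. By \eqref{eq:tri}, their difference violates the last display with $\varphi=\varphi_l$. This proves \eqref{eq:lower}.

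Next we show that little of this dimension is lost outside $E$. Given a sufficiently small $\ve>0$, choose $\eta_1$, independently of $\eta$, such that $\rho_0+\eta_1\in E$ and $|[\rho_0,\rho_0+a]\setminus E|\le\ve a$ for $a\le4\eta_1$. Let $(\rho,\rho')$ be a gap of $E$ in $[\rho_0+\eta,\rho_0+\eta_1]$, and write $\rho=\rho_0+a$. Pick $\rho''\in E\cap[\rho_0+a/4,\rho_0+a/2]$ and $x\in U'$, and let $Q$ be the $\rho$-cell of $x$.

Let $\tilde g(t)$ be the dimension of $W$ modulo the unit ball of the norm in which the elements $\lambda^{t|\alpha|}(u-x)^\alpha y_j^Q$ of each component are orthonormal. It is the exponent of the largest minor, including the empty one, of a matrix whose rows are scaled by $\lambda^{-t|\alpha|}$. Hence $\tilde g$ is convex. By \eqref{eq:compare} and \eqref{eq:poly}, $\tilde g(t)=g(t)+O(p|t-\rho|)$ for $t\in\{\rho'',\rho,\rho'\}$. Therefore
\[
g(\rho)-g(\rho')\le(\rho'-\rho)\Big(\frac{g(\rho_0+a/4)-g(\rho_0+a)}{a/2}+O(p)\Big).
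\]
The gaps with $a$ in one dyadic range have total length $O(\ve a)$. So $g$, and hence $h$, decreases by $O(\ve p)$ in total across the gaps.

Also $h(\rho_0+\eta_1)$ is bounded in terms of $\eta_1$ alone, because the degree at that scale is $O(1/\eta_1)$. Choosing first $\ve$ and then $\eta$ sufficiently small, we deduce from \eqref{eq:lower} that
\[
\int_{E\cap[\rho_0+\eta,\rho_0+\eta_1]}|h'|=\Omega(p)=\Omega(1/\eta).
\]
The integral of $1/(\rho-\rho_0)$ over this range is only $O(\log(1/\eta))$. So, by the choice of $\eta$, we can make $(\rho-\rho_0)|h'(\rho)|$ as large as we please at some density point $\rho$ of $E$.

\Step{6}{operators preserving the group}
Fix such a $\rho$, and a $\rho$-cell $Q$ meeting $U'$. For $x\in U'\cap Q$, let $\|\cdot\|_\tau$ be the maximum over the $(\rho+\tau)$-cell of $x$. Put $a_j=c_j'(\rho)=O(1)$. There are elements
\[
z_j^x\in y_j^Q+\sum_{i<j}\R[u]y_i^Q,
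\]
of degree bounded independently of $\eta$, such that any finitely many of the elements $\lambda^{\rho|\alpha|}(u-x)^\alpha z_j^x$ are straight with rates $-|\alpha|-a_j$.

Indeed, argue by induction on $j$. When $\rho+\tau\in E$, \eqref{eq:tight} shows that the distance from $y_j^Q$ to the earlier generators, with coefficients of a suitable bounded degree, has exponent $c_j(\rho)-c_j(\rho+\tau)$. By monotonicity and the density of $E$ at $\rho$, this exponent is $-a_j\tau+o(\tau)$ for all $\tau$. So Lemma~\ref{lem:straight} gives $z_j^x$. For its polynomial multiples, straightness follows from \eqref{eq:tight}, \eqref{eq:poly} and the triangle inequality when $\rho+\tau\in E$, and then for all $\tau$ as before.

Use these elements as coordinates in each of the $K$ components of $\Lambda$. To the coordinate $(i,j,\alpha)$ attach the numbers $\chi_{ij\alpha}=|\alpha|+a_j$ and $b_{ij\alpha}=b_i$. After passing to a wide regular subset of $U'\cap Q$, the function $\hh$ of Lemma~\ref{lem:split} is the same for all $x$. We have $\hh(\tau\chi)=h(\rho+\tau)+o(\tau)$, and the entries of $\chi$ lie in $[0,\bar\chi]$ with $\bar\chi=O(1/(\rho-\rho_0))$. By Step~5, for any prescribed $L$ we may assume that $|h'(\rho)|\ge4L\bar\chi$.

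Take $T'$ to be a sufficiently small constant multiple of $T$, and let $w=\zeta T$. For sufficiently small $T$ and all $t\in[T',2T']$,
\[
\hh(tb)-\hh(T\chi+tb)\ge3L\bar\chi T.
\]
Let $a=\tau\chi+tb$, with $(\tau,t)$ in the rectangle $[0,T]\times[T',2T']$. Since $b\ge\chi/\bar\chi$ coordinatewise, the mean of $\hh(a-wb)-\hh(a)$ is at least $2Lw$ once $\zeta$ is sufficiently small. This difference is $O(w)$, so it is at least $Lw$ on a proportion of the rectangle that is bounded below independently of $\zeta$ and $T$.

Apply Lemma~\ref{lem:split}, with $2w$ in place of $w$, to each of the finitely many possible sets $S$. Each function $\Delta$ has mean $O(\zeta w)$. So, if $T$ is sufficiently small in terms of $\zeta$, there is a point of the rectangle at which
\[
\rho+\tau\in E,\qquad\hh(a-wb)-\hh(a)\ge Lw,\qquad\Delta(a)=O(\zeta w)\ \text{ for all }S,
\]
and all the errors $o(\tau)$ and $o(t)$ are at most $\zeta w$.

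Now let $\zeta\to0$ slowly, and put $\theta=\lambda^w$. All losses so far are $\theta^{o(1)}$. \emph{From here on, the notation $\lap$, $\dim$, few, wide and small refers to $\theta$ in place of $\lambda$.}

Take $x_0\in U'\cap Q$, and let $Q'$ be its $(\rho+\tau)$-cell. Write the components of $\psi\in\mathcal M^K$ as
\[
\psi_i=\lambda^{b_it}\sum_jq_{ij}y_j^{Q'},
\]
where the $q_{ij}$ are polynomials in $\tilde u=\lambda^{\rho+\tau}(u-x_0)$. All degrees below are bounded by a fixed number. Let $M_c$ be the set on which the coefficients of each $q_{ij}$ are at most $\theta^{-b_ic}$ in absolute value, and put $\bar\Lambda=\Lambda^{(2)}\cap M_0$. Then
\begin{equation}\label{eq:L}
\dim(\bar\Lambda/M_1)\ge L.
\end{equation}
Call a linear operator \emph{admissible} if it acts on each of the $K$ components separately, has norm $\lap1$ on the coefficients, and maps $\bar\Lambda$ into few translates of $\bar\Lambda+M_2$. Sums and products of admissible operators are admissible. For each $x\in U'\cap Q'$, the projections from Lemma~\ref{lem:split} are admissible.

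Choose a $\mathbb Q$-linear map $\phi\colon\R\to\mathbb Q$ such that the $\phi_i=\phi(1/b_i)$ are nonzero integers and the $\phi_{ij}=\phi(a_j/b_i)$ are integers. Let $\mathcal E_x$ multiply the coordinate $(i,j,\alpha)$ at $x$ by
\[
\phi\big((|\alpha|+a_j)/b_i\big)=\phi_i|\alpha|+\phi_{ij}.
\]
On $\bar\Lambda$ it is a fixed integer combination of those projections, so it is admissible. On $(q_{i1},\dots,q_{ir})$ it acts as $\phi_i\langle\tilde u-\tilde x,\nabla\rangle$ plus a triangular polynomial matrix with diagonal $(\phi_{ij})_j$. Hence the admissible operator $D_x=\mathcal E_{x_0}-\mathcal E_x$ acts on the $i$th component as
\begin{equation}\label{eq:D}
\phi_i\langle\tilde x,\nabla\rangle+\text{(a strictly triangular polynomial matrix)}.
\end{equation}
The degree of this matrix is bounded independently of $L$. So is the dimension $n$ of the span of the $D_x$.

Choose a basis $D_1,\dots,D_n$ of maximal volume among the $D_x$. Let $\mathcal H\subset[-1,1]^n$ be the set of coordinate vectors of the $D_x$, and let $\varsigma$ be the linear map sending the vector of $D_x$ to $\tilde x$. By \eqref{eq:nc}, condition \eqref{eq:frost} holds with $\theta$ in place of $\lambda$. The tensor algebra of $\R^n$ acts through the $D_l$. By \eqref{eq:D}, the elements of $\mathcal J$ act strictly triangularly, so $\mathcal J^r$ acts as zero.

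\Step{7}{the contradiction}
Fix $k$. Since $\varsigma$ has a right inverse of norm $\lap1$, formula \eqref{eq:D} lets us recover the coefficients of $\psi$, degree by degree, from its constant terms and from $D_1\psi,\dots,D_n\psi$, with losses $\theta^{o(1)}$. Consider the $\psi\in M_0^{(2)}$ such that $\omega\psi\in M_1$ for all words $\omega$ of length $k$. Up to $\theta^{o(1)}M_1$, they are determined by the constant terms of $\omega\psi$ for the shorter words. So they are covered by $\lap\theta^{C(k)}$ translates of $M_1$, where $C(k)$ is independent of $L$. We take $L>C(k)$.

Put $b_*=\max_ib_i$. Let $\ell\to\infty$ slowly, so that the elements of $\mathcal W_k^{(\ell)}$ are admissible, and $\mathcal W_k^{(\ell+1)}$ and $\mathcal W_k^{(\ell)}$ have the same dimension at resolution $\theta^{-2b_*}$. Let $\psi$ be the difference of two independent uniform elements of a maximal $M_1$-separated subset of $\bar\Lambda$. For each $g\in\mathcal W_k^{(\ell)}$, admissibility gives $g\psi\in(\bar\Lambda+M_2)^{(2)}$ with probability $\gap1$. By \eqref{eq:L}, the probability that $\omega\psi\in M_1$ for all words of length $k$ is small.

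So we can choose $\psi$ such that some word of length $k$ has $\omega\psi\notin M_1$, while $g\psi\in(\bar\Lambda+M_2)^{(2)}$ for a wide set of $g$ in a maximal $\theta^{-2b_*}$-separated subset of $\mathcal W_k^{(\ell)}$. At this resolution, Ruzsa's lemma covers $\mathcal W_k$ by few translates of the difference set of these $g$. Therefore
\begin{equation}\label{eq:orbit}
\mathcal W_k\psi\text{ is covered by few translates of }\bar\Lambda+M_2.
\end{equation}

Let $c_0\in[0,1]$ be the largest number such that $\omega\psi\in\theta^{o(1)}M_{c_0}$ for all words of length $k$. Put $\lambda_i=\lambda^{-b_it}\theta^{b_ic_0}$. By \eqref{eq:tight} and \eqref{eq:poly}, there is $u\in Q'$ such that
\[
\Theta(g)=\big(\lambda_i\,(g\psi)_i(u)\big)_{i\le K}
\]
has largest value $\approx1$ on words of length $k$. This map vanishes on $\mathcal J^r$.

Put $\ve_1=\kappa/(4b_*)$. We claim that for fixed $\ell$ and $0<c\le1$, the set $\Theta(\mathcal W_k^{(\ell)})$ does not contain $\gap\theta^{(1-\ve_1)c}$ points that are $\theta^{-c}$-separated and at distance $\lap\theta^{-c}$ from a line.

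Suppose it does, and let $\xi$ be the unit direction of the line. By \eqref{eq:orbit}, there are as many such points of the form $(\lambda_i\psi'_i(u))_i$ with $\psi'\in\bar\Lambda$, near a parallel line. Let $\nu$ be uniform on corresponding elements $\mathbf F$ of $\prod_lG_{v_l}^{(2)}$. Consider the box
\[
N_u\Big(t-\Big(c_0+\frac{c}{2b_*}\Big)w\Big)=\Big\{\sum_i\alpha_i\lambda_ie_i(u):|\alpha_i|\le\theta^{b_ic/(2b_*)}\Big\}.
\]
On it, $|\alpha|\lap\theta^{c/2}$, and $\langle\xi,\alpha\rangle$ has maximum $\gap\theta^{c/(2b_*)}$. By Lemma~\ref{lem:fibre}(ii), it contains $\gap\theta^{2\ve_1c}$ elements of $G_u^{(2)}$ whose values $\langle\xi,\alpha\rangle$ are $1$-separated. Let $\mu$ be uniform on them.

For these elements, $B_u(F,\mathbf F)=\sum_i\alpha_i\lambda_i\psi'_i(u)$. So, up to a small error, the phase in $\square(\mu,\nu)$ is $\langle\xi,\alpha-\alpha'\rangle(\sigma-\sigma')$, where $\sigma$ denotes position along the line. Now (F2), applied to $\theta^{-c}\langle\xi,\alpha\rangle$ and $\sigma$ with frequency $\theta^c$, bounds the square of its mean by
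\[
\theta^{c+o(1)}\cdot\theta^{-2\ve_1c}\cdot\theta^{-(1-\ve_1)c}=\theta^{-\ve_1c+o(1)}.
\]
Thus $\square(\mu,\nu)$ is small, contrary to Lemma~\ref{lem:group}(ii). This proves the claim.

We have constructed $\theta,\mathcal H,\varsigma,\Theta$ for every fixed $k$. The numbers $m,K,r,s,\ve_1$ and the bound on $n$ do not depend on $k$. Let $k\to\infty$ slowly, keeping the bound in the claim for all fixed $\ell$ and rational $c$. This contradicts Lemma~\ref{lem:sp}, applied with $\theta$ in place of $\lambda$ and $\ve=\ve_1/2$. The proof of Proposition~\ref{prop:key} is complete. \qed

\section{Lower bounds}\label{sec:lower}

The snowflake lift of Goenka and Moore~\cite[Proposition~3.4]{GM} shows that $\gamma_d(\delta)>0$ for $d\ge4$ and small $\delta$. With a better embedding, their construction covers every $\delta$.

\begin{proposition}
For every $\delta\in(0,1/2)$ there is $d_0$ such that $\gamma_d(\delta)>0$ for all $d\ge d_0$.
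\end{proposition}

\begin{proof}
Let $\ve=1/2-\delta$. By a theorem of Kahane~\cite{Kah} (see also Talagrand~\cite{Tal}), there are $n$ and $\varphi\colon\R\to\R^n$ with
\[
(1-\ve)|a-b|\le|\varphi(a)-\varphi(b)|^2\le(1+\ve)|a-b|\qquad\text{for all }a,b\in\R.
\]
For a large integer $M$, consider the points $(Ma,\sqrt M\varphi(a))\in\R^{n+1}$ with $a\in\mathbb Z$. The distance between two of them is
\[
\sqrt{A^2+\vartheta A}=A+\vartheta/2+O(1/M),
\]
where $A=M|a-b|$ is an integer and $|\vartheta-1|\le\ve$. So the set is avoiding, and it has $\Omega_\delta(X)$ points in a ball of radius $X$.
\end{proof}

\section{Concluding remarks}\label{sec:end}

Let $I_k(X)$ be the largest size of a set with integer distances in a ball of radius $X$ in $\R^k$. Goenka and Moore asked for its order of growth when $k\ge3$ \cite[Problem~4.1]{GM}. Their lifting lemma \cite[Lemma~3.3]{GM} and Assouad's theorem~\cite{Ass} give $I_k(X)\le N_d(X+1,\delta)$ for suitable $d$ and $\delta$ depending on $k$. Hence Theorem~\ref{thm:main} gives $I_k(X)=\Theta_k(X)$, as they expected.

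Our proof uses compactness, and it yields no explicit value for $c$ or for $\gamma_d(\delta)$. Konyagin's theorem gives $\gamma_1(\delta)=\gamma_2(\delta)=0$. In dimension three we now have $\Omega_\delta(X^{1-\ve})\le N_3(X,\delta)\le O_\delta(X)$ for $\delta$ small in terms of $\ve$, and the exact order remains open.

\begin{problem}
Is $\gamma_3(\delta)=0$ for every $\delta$? How fast does $\gamma_d(\delta)$ grow with $d$?
\end{problem}

\end{document}
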